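# The removal process without balancedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a $k$-uniform hypergraph $F$ with maximum $k$-density $\rho$. The $F$-removal process deletes uniformly random copies of $F$ from the complete $k$-uniform hypergraph on $n$ vertices for as long as possible. We prove that for every graph $F$ containing a cycle, and for every hypergraph $F$ outside a degenerate family, the process ends with $(c_F+o(1))n^{k-1/\rho}$ edges with high probability, where $c_F>0$ is a constant. Previously, even the exponent was established only for strictly $k$-balanced $F$. For every $F$, degenerate or not, we also show that the process stays close to a binomial random hypergraph until only $O(n^{k-1/\rho})$ edges remain.

## 1. Introduction

Let $k\ge2$ and let $F$ be a $k$-uniform hypergraph, or *$k$-graph*, with at least two edges. The *$F$-removal process* starts with the complete $k$-graph on $n$ vertices. In each step it picks one of the remaining copies of $F$ uniformly at random and deletes its edges. The problem of estimating the number $R_n(F)$ of edges that survive goes back to Bollobás and Erdős.

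We identify hypergraphs with their edge sets and write $v(S)$ for the number of vertices covered by $S$. The *maximum $k$-density* of $F$ is
$$\rho:=\max\Big\{\frac{|S|-1}{v(S)-k}: S\subseteq F,\ |S|\ge2\Big\}.$$
We call $F$ *$k$-balanced* if $F$ attains this maximum, and *strictly $k$-balanced* if $|F|\ge3$ and only $F$ attains it. For strictly $k$-balanced $F$, Joos and Kühn [8] proved that $R_n(F)=n^{k-1/\rho\pm o(1)}$ with high probability, and they raised the question of what happens for other $F$. For graphs, we obtain a sharp answer in all cases except forests, where $R_n(F)=O(n)$ is trivial.

**Theorem 1.1.** *For every graph $F$ that contains a cycle, there is a constant $c_F>0$ such that $R_n(F)/n^{2-1/\rho}$ converges to $c_F$ in probability.*

This is a special case of a theorem about hypergraphs. The *excess* of a nonempty $k$-graph $S$ is
$$\operatorname{exc}(S):=v(S)-k-(|S|-1)/\rho ,$$
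and $S$ is *tight* if its excess is zero. Thus the tight subgraphs of $F$ are its single edges and its subgraphs of maximum density. We call $F$ *degenerate* if it has tight subgraphs $S\subset S'$ with $|S'|=|S|+1$. This forces $1/\rho$ to be an integer. In particular, $F$ is non-degenerate if $\rho>1$, which holds for all graphs containing a cycle. Strictly $k$-balanced $k$-graphs are non-degenerate as well.

**Theorem 1.2.** *For every non-degenerate $k$-graph $F$, there is a constant $c_F>0$ with the following property. Suppose that $p=p(n)\le1$ and $pn^{1/\rho}\to\infty$. Then the final number of edges of the $F$-removal process started at the binomial random $k$-graph $G^{(k)}(n,p)$, divided by $n^{k-1/\rho}$, converges to $c_F$ in $L^1$.*

The case $p=1$ concerns $R_n(F)$. The exponent in Theorem 1.2 is suggested by the heuristic that the process resembles a binomial random $k$-graph. Our last theorem makes this heuristic precise, with no assumption on $F$. Let $H(i)$ be the $k$-graph after $i$ steps of the process started at the complete $k$-graph, kept constant after termination.

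**Theorem 1.3.** *For every $k$-graph $F$ with $r\ge2$ edges, there is a constant $C$ such that the following holds. Let $n^{-1/\rho}\le p\le1$ and $i:=\lfloor(1-p)\binom nk/r\rfloor$. Then there is a coupling with*
$$\mathbb E\,|H(i)\,\triangle\, G^{(k)}(n,p)|\le C\,(pn^{1/\rho})^{-1/(10r)}\,pn^k .$$
*In particular, $\mathbb E R_n(F)=O(n^{k-1/\rho})$.*

We obtain $c_F$ as a limit and do not give a closed formula for it. For degenerate $F$, we prove only the upper bound.

### 1.1. The history of the problem

For the triangle, Spencer [14] and Rödl and Thoma [12] showed that $o(n^2)$ edges survive. Grable [7] saved a power of $n$, and Bohman, Frieze and Lubetzky [5] found the exponent $3/2$. A general theorem of Bennett and Bohman [3] on random greedy matchings saves a power of $n$ for every $F$, but it does not reach the exponent $k-1/\rho$.

Joos and Kühn [8] determined the exponent for strictly $k$-balanced $F$, also for pseudorandom initial hypergraphs, and proved the upper bound $n^{k-1/\rho+o(1)}$ for $k$-balanced $F$. They conjectured a value for the leading constant in the strictly balanced case. This was confirmed for the triangle by OpenAI [10], and Keevash [9] obtained the sharp asymptotics for all strictly $k$-balanced $F$.

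Keevash's main tool is a theorem about random greedy matchings in hypergraphs with few short cycles. Without strict balancedness, the copies of $F$ overlap heavily until the very end of the process. If $F$ is $K_4$ with a pendant edge, then a typical surviving $K_4$ lies in polynomially many copies of $F$. If $F$ is the diamond, then copies share whole triangles. To our knowledge, no general result determined the exponent in such cases.

## 2. Outline of the proof

Let $\tau:=n^{-1/\rho}$ and $N:=\binom nk$. We measure the edge density as $K\tau$, so the process should end when $K$ is of constant order.

In the first part, we follow the process down to a large constant $K$. We keep the current hypergraph and a binomial random hypergraph between two nearly regular hypergraphs, and call this configuration a *frame*. The binomial hypergraph supplies spectral information, which shows that irregularities grow more slowly than the frame allows. A small exceptional set of edges is repaired at every scale. By a theorem of Censor-Hillel, Haramaty and Karnin [6], these repairs barely affect the future.

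At this point the process differs from a binomial hypergraph in $K^{1-c}\tau N$ edges, which is more than the final number of edges. In the second part, we show that deleting one edge changes the expected outcome by at most $K^{-1+c/2}$ in mean square, so the difference is forgotten. The proof is a gradient estimate in the spirit of Bakry and Émery [2]. It does not require us to solve the equations that govern the last phase, which is why arbitrary overlaps between copies can be handled.

It then remains to consider the process started at $G^{(k)}(n,K\tau)$ for fixed $K$, where a local limit argument applies. The continuous-time formulation follows Spencer [14], and Section 6 uses small bites as in Rödl's nibble [11].

## 3. Organization of the paper

Sections 4 and 5 contain notation and basic estimates. The first part of the proof occupies Sections 6 and 7, and the second part occupies Sections 8 and 9. Section 10 treats the local limit, and Section 11 proves the main theorems.

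## 4. Notation

Fix $F$ with $r\ge2$ edges and, without loss of generality, no isolated vertices. Let $V$ be the set of $k$-subsets of $[n]$. From now on, *graph* means a subset of $V$. A graph is *$p$-random* if it contains each edge independently with probability $p$. Copies are labelled, that is, they are given by injections into $[n]$. This does not change the process.

A *kernel* is a real $V\times V$ matrix. For $a\colon V\to\mathbb R$, we write $a(U):=\sum_{e\in U}a_e$ and $|a|_1:=\sum_e|a_e|$. Implicit constants may depend on $F$ and on the order of the moment under consideration. We extend the probability space by fresh randomness whenever a coupling requires it.

## 5. Removal process

Every edge lies in the same number $D=\Theta(n^{v(F)-k})$ of copies of $F$. By the definition of $\rho$, for every $S\subseteq F$ and $a\geq1$,
$$\text{any $a$ given edges lie in } O(\tau^{a-1}n^{v(S)-k})\text{ copies of }S.\tag{5.1}$$
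Give each copy of $F$ an independent Poisson clock of rate $w:=1/(D\tau^{r-1})$. When a clock rings and its copy is present, we delete the copy. For a graph $G$ and distinct $e,f\in V$, let
$$d_G(e):=w\,|\{F'\ni e: F'\setminus e\subseteq G\}|,\qquad d_G(e,f):=w\,|\{F'\subseteq G: e,f\in F'\}|,$$
where $F'$ ranges over copies of $F$. Let $d_G(e,e):=0$.

Given a *scale* $1\le K\le1/\tau$, we always write
$$p:=K\tau,\qquad \eta:=K^{-1/(20r)},\qquad t(K):=\frac{K^{1-r}}{r-1},\qquad A_G(e,f):=K^{1-r}d_G(e,f).$$
The inverse function $K(t)$ of $t(K)$ satisfies $K'(t)=-K(t)^r$. A process that begins with a $K\tau$-random graph is started at time $t(K)$.

**Lemma 5.1.** *Let $0<\lambda\le\sigma\le1$. Let $\xi_e\ge0$ be independent with $\mathbb E\xi_e^i=O(\sigma^{1-i})$ for each $i\geq1$. Let $\pi$ be a nonnegative weighting of sets of bounded size with $\sum_{S\supseteq U}\pi(S)=O(\lambda^{|U|})$ for all $U$. Then $Y:=\sum_S\pi(S)\prod_{e\in S}\xi_e$ satisfies $\|Y-\mathbb EY\|_{L^j}=O((\lambda/\sigma)^{1/2})$.*

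*Proof.* Let $j$ be even and expand the $j$-th central moment. A tuple $(S_1,\dots,S_j)$ contributes only if each set meets another one. In that case we may order it so that at least $j/2$ sets meet an earlier set. The corresponding expectation is $O(\sigma^{|\bigcup S_i|-\sum|S_i|})$. Summing over the sets that share $a$ elements with the earlier sets gives a factor $O((\lambda/\sigma)^a)$. ∎

**Lemma 5.2.** *Let $B$ be a random graph with $\mathbb P[U\subseteq B]=O_{|U|}(p^{|U|})$ for all $U$, and let $\emptyset\ne S\subseteq F$. Let $\deg_S(e)$ be the number of copies of $S$ in $B$ that contain $e$.*

1. $\mathbb E\sum_e\deg_S(e)^j=O((n^{v(S)-k}p^{|S|-1})^j\,pN)$.
2. *For every random $X\subseteq B$, the expected number of copies of $S$ in $B$ that meet $X$ is $O(n^{v(S)}p^{|S|}(\mathbb E|X|/pN)^{1/2})$.*
3. $\mathbb E\sum_{e,f}A_B(e,f)^j=O(K^{1-j}pN)$.

*Proof.* Expand the moments and choose the copies one at a time. By (5.1), the copies that share exactly $a\ge1$ edges with what has been chosen contribute a factor $O(K^{1-a}n^{v(S)-k}p^{|S|-1})$. This proves (1). It also proves (3), where $a\ge2$ for all copies but the first. Part (2) follows from (1) and the Cauchy–Schwarz inequality. ∎

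We use the following theorem of Censor-Hillel, Haramaty and Karnin [6]. *Build a maximal independent set of a finite graph greedily along a uniformly random vertex order. If a fixed vertex is deleted and the order is kept, then the expected number of other vertices whose membership changes is at most one.*

**Lemma 5.3.** *Run the process for time $t$ from graphs $G\subseteq H$, using the same clocks. The expected size of the symmetric difference of the outcomes is at most $\sum_{e\in H\setminus G}(1+2rt\,d_H(e))$.*

*Proof.* Condition on the set of copies in $H$ whose clocks ring. Their first rings come in uniformly random order, and the deleted copies form the greedy independent set in their intersection graph. Remove the copies that meet $H\setminus G$ one at a time and apply the theorem above. ∎

## 6. Independent deletion

In this section, we show that over a short period the process is close to one in which edges are deleted independently.

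**Lemma 6.1.** *Run the process for time $t$ from a fixed graph $G$, and let $G'$ be the outcome. Suppose that $t\,d_G(e)=O(1)$ and $t\,d_G(e,f)\le\kappa$ for all $e,f\in G$, where $\kappa$ is small. Let $(x_e)_{e\in G}$ solve*
$$\dot x_e=-w\sum_{e\in F'\subseteq G}\ \prod_{f\in F'}x_f,\qquad x_e(0)=1.$$
*Then $G'$ can be coupled with a set $P$ containing each $e\in G$ independently with probability $x_e(t)$ so that $E:=G'\triangle P$ satisfies*
$$\mathbb P[e\in E]=O(\kappa^{1/(4r)})\qquad\text{and}\qquad\|a(E)\|_{L^j}=O(\kappa^{1/(4r)})$$
*for all $e\in G$ and all $a\colon G\to[0,\kappa]$ with $|a|_1\le1$.*

*Proof.* Rescale so that $t=1$. For a random set $X$, let $[X]$ be the supremum of all $\mathbb P[e\in X]$ and $\|a(X)\|_{L^j}$ with $e,a$ as above. We estimate the norms. The estimates for the probabilities follow in the same way by taking expectations, with $a$ an arbitrary probability vector.

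If $Y$ is a sum of adapted increments in $[0,b]$ with compensator $\Lambda$, then $\mathbb E\exp((Y-2\Lambda)/b)\le1$. Hence
$$\|Y\|_{L^j}\le2\|\Lambda\|_{L^j}+O(b).\tag{6.1}$$

Divide time into steps of length $\gamma:=1/\lceil\kappa^{-1/(4r)}\rceil$. Suppose that the graph $G_i$ after $i$ steps is coupled with a set $P_i$ that has independent marginals $x_e(i\gamma)$, and let $E_i:=G_i\triangle P_i$. Put
$$\lambda_e:=1-\frac{x_e((i+1)\gamma)}{x_e(i\gamma)}=\gamma w\sum_{e\in F'\subseteq G}\ \prod_{f\in F'\setminus e}x_f(i\gamma)+O(\gamma^2).$$
Let $Z$ be the union of the copies in $P_i$ that ring during the next step. We first compare $Z$ with a set whose edges are chosen independently.

Let $\sigma:=\gamma^2$ and let $\nu_e$ be independent Poisson variables of mean $\sigma$. For $e\in P_i$, let $Y_e$ be $\nu_e$ plus the number of rings in this step of copies in $P_i$ that contain $e$. Let
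$$L_e:=\gamma w\sum_{e\in F'\subseteq G}\ \prod_{f\in F'\setminus e}\frac{\mathbf 1[f\in P_i]\,\nu_f}{\sigma}.$$
Lemma 5.1 with $\lambda=\kappa^{1/r}$ gives $\|L_e-\lambda_e\|_{L^j}=O(\gamma^2)$.

A Poisson variable $\nu$ satisfies $\mathbb E[\nu g(\nu)]=\mathbb E\nu\cdot\mathbb Eg(\nu+1)$. We apply this to each summand of $Y_e$, and then in reverse to the variables $\nu_f$. Conditionally on $P_i$, this yields
$$\mathbb E[Y_e\,g(Y)]=\mathbb E[(\sigma+L_e)\,g(Y+\mathbf 1_e)].$$
Now condition on $P_i$ and $(Y_f)_{f\ne e}$. Let $\pi_e$ be the conditional probability that $Y_e\ge1$, and let $\delta_e$ be the conditional expectation of $\sigma+|L_e-\lambda_e|$. Taking $g$ independent of $Y_e$ gives $\pi_e\le\lambda_e+\delta_e$. Multiplying such a $g$ by $\mathbf 1[Y_e=1]$ gives $\pi_e\ge\lambda_e(1-\pi_e)-\delta_e$. Thus $|\pi_e-\lambda_e|\le2\delta_e+\lambda_e^2$, which has $L^j$-norm $O(\gamma^2)$.

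Reveal the events $\{Y_e\ge1\}$ one at a time, and couple each maximally with an independent event of probability $\lambda_e$. This produces a set $Z^0\subseteq P_i$ such that $P_{i+1}:=P_i\setminus Z^0$ has independent marginals $x_e((i+1)\gamma)$. By conditional Jensen and (6.1), we have $[Z\triangle Z^0]=O(\gamma^2)$.

Among the copies in $G$ that ring during this step, let $Z'$ be the union of those that meet $E_i$, and let $Z''$ be the union of those that meet another ringing copy. Then
$$E_{i+1}\subseteq E_i\cup(Z\triangle Z^0)\cup Z'\cup Z''.$$
The function $a'_f:=w\sum_{f\in F'\subseteq G}a(F')$ has entries $O(\kappa)$ and sum $O(1)$. So (6.1) gives $[Z']=O(\gamma[E_i]+\kappa)$. In the same way, the union $X$ of all ringing copies has $[X]=O(\gamma)$. The copies that meet an earlier ringing copy therefore contribute $O(\gamma^2)$, and by time reversal $[Z'']=O(\gamma^2)$. Altogether,
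$$[E_{i+1}]\le(1+O(\gamma))[E_i]+O(\gamma^2),$$
and so $[E]=O(\gamma)$. ∎

## 7. Frames

Fix a small $\theta>0$ and a large integer $M\geq 2r$, both depending only on $F$. They are determined by the proofs of Lemmas 7.4 and 9.2, respectively. Let $q:=20r(M+r+1)$, and let $K_0$ be sufficiently large. All scales in this section are at least $K_0$. For a random function $y$ on $V$, let
$$\|y\|_j:=\Big(\frac1{pN}\,\mathbb E\sum_e|y_e|^j\Big)^{1/j}.$$

Consider a random triple $(B^-,B,W)$ in which $W$ is $p$-random and $B^-\subseteq B\cap W$. Let
$$y_e:=\max\{|K^{1-r}d_B(e)-1|,\ |K^{1-r}d_{B^-}(e)-1|\}$$
for $e\in B$, and $y_e:=0$ otherwise. The triple is a *$K$-frame* if the following hold.

- **(F1)** Always $y_e\le1$ and $A_B(e,f)\le K^{-1/2}$ for all $e,f$.
- **(F2)** $\|y\|_q\le\eta^2$ and $\|y\|_{10q}\le\eta$.
- **(F3)** $\mathbb E|W\setminus B|\le\eta^{8q}pN$.
- **(F4)** $\mathbb P[U\subseteq B]\le p^{|U|}\exp(\theta^{-3|U|}\eta)$ for all $U\subseteq V$.

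A random graph $G$ *lies in* the frame if $B^-\subseteq G\subseteq B$. Frames and graphs in them are always independent of the clocks after time $t(K)$. For such $G$, the kernel $A_G$ is symmetric with row sums at most $2r$, so it has norm at most $2r$ on every $\ell^j$.

A copy in $B$ with exactly one edge outside $B^-$ contributes to $d_B(f)-d_{B^-}(f)$ for each of its other edges $f$. Hence at most $4|y|_1$ edges $e\in B\setminus B^-$ have $y_e\le1/2$, and
$$\mathbb E|B\setminus B^-|\le6\,\mathbb E|y|_1=O(\eta^2pN).\tag{7.1}$$

### 7.1. The spectrum

Let $\bar A(e,f):=|\{F':e,f\in F'\}|/D$ for $e\ne f$, with zero diagonal. All powers of $\bar A$ depend only on $|e\cap f|$, so $\bar A$ has at most $k+1$ distinct eigenvalues.

The kernel $\bar A$ is a nonnegative combination of the operators that average over all $f$ with $|e\cap f|=j$. Each of these is within $O(1/n)$ in norm of the positive semidefinite operator that passes to a random $j$-subset and then to a random $k$-superset. Thus the eigenvalues of $\bar A$ lie in $[-O(1/n),r]$. Let $\chi(x)$ be $x$ times the minimal polynomial of $\bar A$. Our aim is to show that $\chi(A_G)$ is nearly zero.

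Call a nonnegative random variable *small* if its expectation is $O(\eta^{4q}pN)$. For random kernels, write $Q\approx Q'$ if there is a small $Z$ such that
$$|\langle a,(Q-Q')b\rangle|\le O(\eta^{1/2})(|a|_1+|b|_1)+Z\qquad\text{for all }a,b\in[-1,1]^V.$$
Call $Q$ *tame* if $s_e:=\sum_f(|Q(e,f)|+|Q(f,e)|)$ makes $\sum_es_e^2\mathbf 1[s_e>C]$ small for some constant $C$.

If $Q\approx0$ and both $Q$ and $Q'$ are tame, then $QQ'\approx0\approx Q'Q$. Indeed, split $Q'b$ according to whether the value $s_e$ for $Q'$ exceeds $C$. The bounded part has $\ell^1$-norm $O(|b|_1)$ plus a small term, and the contribution of the other part is small.

**Lemma 7.1.** *Let $\pi$ be a nonnegative weighting of $j$-tuples of distinct edges such that the tuples with $i\ge1$ prescribed entries have total weight $O(\tau^{i-1})$. Let $W$ be $p$-random. For $e,f\in W$, put*
$$Q(e,f):=\frac1p\sum\pi(e,f,e_3,\dots,e_j)\prod_{i\ge3}\frac{\mathbf 1[e_i\in W]}p,\qquad \bar Q(e,f):=\frac1p\sum\pi(e,f,e_3,\dots,e_j),$$
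*and let both kernels vanish elsewhere. Then $Q$ and $\bar Q$ are tame and $Q\approx\bar Q$.*

*Proof.* Tameness follows from Lemma 5.1 with a large moment. For the comparison, we decouple the positions and thin out the first two, so that a union bound over the test functions becomes affordable.

Let $\gamma:=\eta^3$ and partition $V$ uniformly at random into $V_1,\dots,V_j$. For $i\ge3$, let $\mu_i:=(j/p)\mathbf 1_{W\cap V_i}$. For $i\le2$, let $W_i$ be a $\gamma$-random subset of $W\cap V_i$ and let $\mu_i:=(j/\gamma p)\mathbf 1_{W_i}$. Put
$$\Lambda_i:=\sum\pi(e_1,\dots,e_j)\,a_{e_1}b_{e_2}\prod_{l\le i}\mu_l(e_l)\prod_{l>i}j\mathbf 1[e_l\in V_l],\qquad u:=|\mu_1a|_1+|\mu_2b|_1.$$
Then $\langle a,(Q-\bar Q)b\rangle=p\,\mathbb E[\Lambda_j-\Lambda_2\mid W]$ and $p\,\mathbb E[u\mid W]\le|a|_1+|b|_1$. It therefore suffices to prove, for $i\ge3$ and some constant $C'$, that
$$\mathbb E\sup_{a,b}(\Lambda_i-\Lambda_{i-1}-C'\eta u)=O(\eta^{4q}N).\tag{7.2}$$
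The supremum is attained at functions with values in $\{0,\pm1\}$ that are supported on $W_1$ and $W_2$.

Condition on the partition and on $\mu_1,\dots,\mu_{i-1}$. Then
$$\Lambda_i-\Lambda_{i-1}=\sum_{e\in V_i}c_e\Big(\frac{\mathbf 1[e\in W]}p-1\Big),$$
where $c_e$ is the part of $\Lambda_{i-1}$ with $e_i=e$. For $a=b=1$, consider the numbers $c_e$, and also the parts of $\Lambda_{i-1}$ with $e_1=f$ with the factor $\mu_1(f)$ omitted. These have bounded means, and Lemma 5.1 applies to them with $\lambda/\sigma=\tau/(\gamma p)\le K^{-1/2}$. So we may discard all tuples through an $e$ or $f$ for which this number exceeds a large constant $C$, at a cost of $O(\eta^{4q}N)$ in (7.2).

After this, $|c_e|\le C$ and $\sum|c_e|\le Cu$ for all $a,b$. With $C':=C^2+1$, we obtain
$$\mathbb E\exp\big(\eta p(\Lambda_i-\Lambda_{i-1}-C'\eta u)\big)\le\exp(-\eta^2pu)\le\exp(-(|a|_1+|b|_1)/\eta).$$
The sum of the right side over all $a,b$ is at most $\exp(2\exp(-1/\eta)|W_1\cup W_2|)$. By Jensen's inequality, the conditional expectation of the supremum is at most $2\exp(-1/\eta)|W_1\cup W_2|/(\eta p)$. This proves (7.2). ∎

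The last step of the next proof passes from sets to functions by level sets, as in Bilu and Linial [4].

**Lemma 7.2.** *Let $G$ lie in a $K$-frame. There is a random variable $Z$ with $\mathbb EZ=O(\eta^{3q}pN)$ such that, for $j\in\{2,q\}$ and all $z\in[-1,1]^V$,*
$$\sum_e|(\chi(A_G)z)_e|^j\le O(1/\log K)\sum_e|z_e|^j+Z.$$

*Proof.* For a deterministic kernel $Q$, let $Q_W(e,f):=Q(e,f)\mathbf 1[e,f\in W]/p$. Lemma 7.1 gives $A_W\approx\bar A_W$.

A copy counted by $(A_B-A_{B^-})(e,f)$ has an edge outside $B^-$, and this edge differs from $e$ or from $f$. Hence
$$\langle|a|,(A_B-A_{B^-})|b|\rangle\le2\sum_ey_e(|a_e|+|b_e|).$$
By (F2), the number of edges with $y_e>\eta^{1/2}$ is small. By (F3) and Lemma 5.2(2), the copies that meet $W\setminus B$ make a small total contribution to $A_W$. Thus $A_G\approx A_{B^-}\approx A_W\approx\bar A_W$.

Every positive power of $\bar A$ has entries $O(\tau)$. Lemma 7.1 with $\pi(e,f,g)=\bar A^\ell(e,g)\bar A(g,f)$ therefore gives $(\bar A^\ell)_W\bar A_W\approx(\bar A^{\ell+1})_W$. Here tuples with a repeated entry contribute only $O(1/K)$ times a tame kernel. By induction, $A_G^\ell\approx(\bar A^\ell)_W$ for $1\le\ell\le k+2$. Since $\chi(0)=0$ and $\chi(\bar A)=0$, the kernel $Q:=\chi(A_G)$ satisfies $Q\approx0$. Let $Z_0$ be the corresponding small variable.

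The kernel $Q$ has bounded absolute row sums. Let $L:=\log K$. For $s>0$, split $z=z'+z''+z'''$ according to whether $|z_e|\le s/L$, $s/L<|z_e|\le sL$ or $|z_e|>sL$. Then $|Qz'|\le s/3$, and $|Qz'''|$ exceeds $s/3$ on $O(|z'''|_1/s)$ edges. Let $U:=\{|Qz''|>s/3\}$. Testing $Q\approx0$ against $z''/(sL)$ and the signs of $Qz''$ on $U$ gives
$$|U|=O\big(L\eta^{1/2}|\{e:|z_e|>s/L\}|+LZ_0\big).$$
We integrate these bounds against $js^{j-1}\,ds$ over the bounded range of $|Qz|$, and obtain
$$\sum_e|(Qz)_e|^j=O(L^{1-j}+\eta^{1/2}L^{j+1})\sum_e|z_e|^j+O(LZ_0).\qquad∎$$

### 7.2. Tracking frames

**Lemma 7.3.** *Suppose that $(B^-,B,W)$ satisfies (F4), and satisfies (F2) and (F3) with the right sides divided by $4r$. Let $X$ be the set of edges $e\in B$ at which (F1) fails. Then $\mathbb E\sum_{e\in X}(1+y_e)=O(\eta^{10q}pN)$, and $(B^-\setminus X,B\setminus X,W)$ is a $K$-frame.*

*Proof.* By Lemma 5.2(3), the codegree condition fails at $O(\eta^{30q}pN)$ edges in expectation. So for $j\in\{q,10q\}$,
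$$\mathbb E\sum_{e\in X}(1+y_e)\le(2\|y\|_j^j+O(\eta^{30q}))\,pN.$$
Deleting $X$ lowers each remaining normalized degree by at most $2$, and the total decrease is at most $r\sum_{e\in X}(1+y_e)$. Hence $\|y\|_j$ increases by at most $2r\|y\|_j+O(\eta^3)$. ∎

**Lemma 7.4.** *Let $G$ lie in a $K$-frame $(B^-,B,W)$ and let $\theta^2\le\beta\le\theta$. Run the process from $G$ between the times $t(K)$ and $t(\beta K)$, and let $G'$ be the outcome. Then there is a graph $G''$ in a $\beta K$-frame $(B_1^-,B_1,W_1)$ with $B_1\subseteq B$ and $\mathbb E|G'\triangle G''|=O(\eta^qpN)$.*

*Proof.* Conditionally on the frame and on $G$, Lemma 6.1 applies with $\kappa=\Theta(K^{-1/2})$. We first estimate the solution $x$, and then we construct the new frame.

Let $s:=\log(K/K(t))$ and write $x_e=\exp(-s)(1+h_e)$. Let $z_e:=K^{1-r}d_G(e)-1$. Extend $h$ and $z$ by zero outside $G$, so that $|z|\le y$. The differential equation becomes
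$$\frac{dh_e}{ds}=-(1+h_e)\Big(K^{1-r}w\sum_{e\in F'\subseteq G}\ \prod_{f\in F'\setminus e}(1+h_f)-1\Big).$$
Since $|h|\le\theta^{-2}$, the right side is $O(|z|+A_G|h|)$, and Grönwall's inequality gives $\|h\|_{2q}=O(\|z\|_{2q})$. More precisely, the right side equals $-z-A_Gh+O(z^2+h^2+A_Gh^2)$. Interpolating between the two bounds in (F2) gives $\|z\|_{2q}^2\le\eta^{26/9}$. Therefore
$$\Big\|h(s)+\int_0^s\exp(-s'A_G)z\,ds'\Big\|_q=O(\eta^{26/9}).$$

Newton interpolation at the roots of $\chi$ writes $\exp(-sx)$ as a polynomial of degree at most $k+1$ plus $\chi(x)$ times an entire function. The roots are at least $-O(1/n)$, so the coefficients of the polynomial are at most $C(1+s)^{k+1}$, where $C$ depends only on $k$ and $r$. By Lemma 7.2, the multiple of $\chi$ contributes $O((\log K)^{-1/q}\eta^2)$. As $K_0$ is large, at the end of the period we have
$$\|h\|_q\le C_1(\log(1/\theta))^{k+2}\eta^2,\tag{7.3}$$
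where $C_1$ depends only on $k$ and $r$.

Realize the set in Lemma 6.1 as $P=\{e\in G:u_e\le\beta(1+h_e)\}$, where $(u_e)_{e\in V}$ are independent and uniform on $[0,1]$. Let $g:=\min\{|h|,\eta\}$ and $E:=G'\triangle P$. Define
$$\begin{aligned}
B_1&:=\{e\in B:u_e\le\beta(1+g_e)\}\cup E, & W_1&:=\{e\in W:u_e\le\beta\},\\
B_1^-&:=\{e\in B^-:u_e\le\beta(1-g_e)\}\setminus E, & G''&:=(G'\cap B_1)\cup B_1^-.
\end{aligned}$$
The graphs $G'$ and $G''$ differ only where $|h|>\eta$. By (7.3), this happens at $O(\eta^qpN)$ edges in expectation.

Let $y'$ be the function $y$ of the new triple at scale $\beta K$. By Lemmas 5.1 and 6.1,
$$y'_e\le y_e+2^r(A_Bg)_e+\zeta_e,$$
where the conditional $L^j$-norm of $\zeta_e$ is $O(K^{-1/(8r)})=O(\eta^{5/2})$. Each edge of $B$ belongs to $B_1$ with conditional probability at most $2\beta$. So, with the norm on the left taken at the new scale,
$$\|y'\|_j\le2\|y\|_j+2^{r+2}r\|g\|_j+O(\eta^{5/2}).$$
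We bound $\|g\|_q$ by (7.3) and $\|g\|_{10q}$ by $2\eta$. The new value of $\eta$ is at least $\theta^{-1/(20r)}\eta$. Hence (F2) holds with a factor $4r$ to spare if $\theta$ is small. The same is true of (F3), since $\mathbb E|W_1\setminus B_1|\le\beta\,\mathbb E|W\setminus B|$.

Finally, for $U\subseteq B$, the conditional probability that $U\subseteq B_1$ is at most
$$(\beta(1+\eta))^{|U|}+|U|\eta\le\beta^{|U|}\exp(\theta^{-3|U|}\eta).$$
This gives (F4), because $\eta$ at least doubles. We now apply Lemma 7.3 and delete the set $X$ from $G''$ as well. ∎

**Lemma 7.5.** *Let $K_0\le K\le\theta K_1$. Start the process $(G_t)$ at time $t(K_1)$, from a graph in a $K_1$-frame or from a $K_1\tau$-random graph. Then there is a graph $H$ in a $K$-frame $(B^-,B,W)$ with the following properties.*

1. *The process $(H_t)$ started from $H$ at time $t(K)$ with the same clocks satisfies $\mathbb E|G_t\triangle H_t|\le(1+t)K^{-M}\tau N$ for all $t\ge t(K)$.*
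2. *For $\emptyset\ne S\subseteq F$, the expected number of copies of $S$ in $G_{t(K)}$ that do not lie in $B$ is $O(K^{-1}n^{v(S)}\tau^{|S|})$.*

*Moreover, $B$ is contained in the upper graph of the initial frame, or in the initial random graph.*

*Proof.* If the initial graph $W$ is random, Lemma 5.1 allows us to apply Lemma 7.3 to $(W,W,W)$. We regard this as an initial repair. Choose scales $K_1>\dots>K_\ell=K$ with consecutive ratios in $[\theta^2,\theta]$, and apply Lemma 7.4 repeatedly.

By Lemma 5.3 and the choice of $q$, the repair following scale $K_i$ changes the graph at any later time $t$ by $O((1+t)K_i^{-M-1}\tau N)$ edges in expectation. The initial repair satisfies the same bound. Summing proves (1). A copy counted in (2) is destroyed by one of the repairs. Applying Lemma 5.2(2) at each scale and summing proves (2). ∎

## 8. Blocks

In Sections 8 to 10, the $k$-graph $F$ is non-degenerate. We fix $T\ge1$ and a scale $K$ that is large in terms of $F$ and $T$, and $o(1)$ refers to $n\to\infty$.

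The excess is submodular on pairs of graphs that share an edge. Hence two such tight graphs have a tight union and a tight intersection, provided that their union has no subgraph of negative excess. In particular, the maximal tight subgraphs of $F$ partition its edges. We call them *blocks*. Some block has at least two edges, and every subgraph of $F$ that meets two blocks has positive excess.

Two edges are *adjacent* in a graph $G$ if they lie in a common copy of a block in $G$. All distances refer to this adjacency. Let $d^*_G(e,f)$ be the total rate of the copies of $F$ in $G$ that contain $e$ and $f$ in different blocks.

**Lemma 8.1.** *There is $R=R(n)\to\infty$ such that, for large $n$, every $K$-frame has a subgraph $B^*\subseteq B$ with $\mathbb E|B\setminus B^*|\le K^{-M-r}\tau N$ in which*

- **(B1)** *every edge lies in at most $K^r$ copies of blocks,*
- **(B2)** *no subgraph with at most $4rR$ edges has negative excess, and*
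- **(B3)** *$d^*_{B^*}(e,f)\le(rK^r)^{-2R}$ for all $e,f$.*

*Proof.* Delete all edges involved in a violation. For (B1), use Lemma 5.2(1) with a large moment. For fixed $R$, (F4) shows that (B2) is violated $o(\tau N)$ times in expectation. Two copies counted by $d_B^*(e,f)$ intersect in a graph of positive excess, so the counting in Lemma 5.2 gives $\mathbb E\sum_{e,f}d_B^*(e,f)^2=o(\tau N)$. Now let $R$ grow slowly. ∎

We say that two sets of edges are *far* if their distance is at least $R/2$. A copy of $F$ is *scattered* if its blocks have pairwise distance at least $R$ in $B^*$. By (B1) and (B3), the following hold in $B^*$.

- The copies that are not scattered have total rate $o(|B|)$.
- For any $h$ and $e$, the copies through $h$ in which some edge outside the block of $h$ is not far from $e$ have total rate $o(1)$.

The next lemma is the reason for the non-degeneracy assumption.

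**Lemma 8.2.** *Let $h\in G\subseteq B^*$ and let $U\subseteq G\setminus h$ have bounded size. The copies $F'\subseteq G$ through $h$ for which $F'\setminus h$ is not far from $U$ in $G\setminus h$ have total rate at most $r|U|\max_fd_G(h,f)+o(1)$.*

*Proof.* We may assume that $U=\{e\}$. Apart from copies of total rate $o(1)$, the block of $h$ in $F'$ meets a tight graph with at most $rR$ edges that contains $e$ and avoids $h$.

Consider two such blocks $C$ and $C'$. Both meet a tight graph $S$ with $h\notin S$ and $|S|\le2rR$. If $C\cap C'=\{h\}$, then by (B2) both $S\cap C$ and
$$(S\cup C')\cap C=(S\cap C)\cup\{h\}$$
are tight. This contradicts non-degeneracy. So all the copies in question contain a second edge of one fixed $C$. ∎

We need to follow the number of edges and, for each block $C$, the maximum number $\nu_C(G)$ of edge-disjoint copies of $C$. We replace the latter by the more local quantity
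$$\phi_C(G):=\min_{u\in[0,1]^V}\Big(\sum_eu_e^2+\sum_{C'\subseteq G}\max\{1-u(C'),0\}^2\Big),$$
where $C'$ ranges over copies of $C$. It is at least $\nu_C(G)/(r+1)$ and at most the number of copies of $C$. An *observable* is one of the functions $\phi_C$ or the function $G\mapsto|G|$. Deleting an edge changes an observable by at most one.

For an observable $\phi$ and $t\le T$, let $\Phi_t(G)$ be the expected value of $\phi$ at time $T$ when the process is started from $G$ at time $t$. The *second difference* of a function $\psi$ at $G$ with respect to $U,U'$ is
$$\psi(G)-\psi(G\setminus U)-\psi(G\setminus U')+\psi(G\setminus(U\cup U')).$$

**Lemma 8.3.** *Let $G\subseteq B^*$ and let $U,U'\subseteq G$ be far in $G$ and of bounded size. Then the second difference of $\Phi_t$ at $G$ with respect to $U,U'$ is $o(1)$, uniformly in all choices.*

*Proof.* By telescoping, we may assume that $U=\{f\}$ and $U'=\{g\}$.

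We first show that the second difference of $\phi_C$ with respect to edges $f,g$ at distance at least $\ell$ is $O_K(1/\ell)$. By strong convexity, the minimizers for the four graphs are within $O(1)$ of each other in $\ell^2$. Let $u,u'$ be the minimizers for the two graphs that carry the same sign. For some $1\le i<\ell-1$, the sum of $(u_e-u'_e)^2$ over the edges at distance $i$ or $i+1$ from $f$ is $O(1/\ell)$. Exchange $u$ and $u'$ within distance $i$ of $f$. This gives test vectors for the other two graphs. Only copies meeting both layers affect the total cost, and the penalty has a Lipschitz derivative, so the total cost changes by $O_K(1/\ell)$. The same argument applies with the signs reversed.

Now let $X_f$ be the set of edges that can be reached from $f$ through a sequence of intersecting copies in $G$ ringing at increasing times in $[t,T]$. Deleting $f$ at the start changes the outcome only within $X_f$. Comparison with a branching process gives $\mathbb E|X_f|^2=O_K(1)$. For given clocks, the second difference of the outcome is at most $2|X_f|$ in absolute value. It is $O_K(|X_f||X_g|/\ell)$ if $X_f$ and $X_g$ have distance at least $\ell$.

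It remains to show that, for fixed $\ell$, the distance is smaller with probability $o(1)$. Up to an arbitrarily small probability, this event gives a walk of bounded length from $f$ to $g$ whose steps use adjacency or distinct ringing copies. As $f$ and $g$ are far, some step passes between different blocks of a copy. The expected number of such walks is bounded by a bounded sum of $(f,g)$-entries of products of symmetric kernels with bounded row sums. One factor of each product has entries $o(1)$ by (B3), so this number is $o(1)$. ∎

## 9. Influences

This section shows that all graphs in a frame have nearly the same future.

**Lemma 9.1.** *If $G$ lies in a $K$-frame $(B^-,B,W)$ and $n$ is large, then*
$$\mathbb E|\Phi_{t(K)}(G)-\Phi_{t(K)}(W)|=O(\eta^{1/2}\tau N).$$

For $e\in G$, the *influence* of $e$ at time $t$ is $I_e(G):=\Phi_t(G)-\Phi_t(G\setminus e)$. Lemma 5.3 gives
$$|I_e(G)|\le1+2rT\,d_G(e),\tag{9.1}$$
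which is at most $K^r$ for $G\subseteq B$. On average, influences are much smaller.

**Lemma 9.2.** *In the setting of Lemma 9.1, at time $t(K)$ we have*
$$\mathbb E\sum_{e\in G\cap B^*}I_e(G\cap B^*)^2\le K^{-1}\eta^{-1}\tau N.$$

*Proof.* Let $\varepsilon>0$ be small in terms of $F$. Run the process $(G_t)$ from $G\cap B^*$ until $K(t)=K^\varepsilon$. We show that the expected sum of the squared influences, together with an auxiliary term, grows almost like $1/K(t)$. We then apply (9.1) at the end of the period.

*Setup.* Let $\lambda:=K^{\varepsilon/8}$ and $L:=\lceil8(r+1)/\varepsilon\rceil$. A set $U\subseteq B^*\setminus e$ is an *$\ell$-set at $e$* if it has at most $r\ell$ edges, all within distance $\ell$ of $e$ in $B^*$. Let
$$J_e(G):=\max\ \lambda^{1-\ell}|I_e(G)-I_e(G\setminus U)|,$$
where the maximum is over $1\le\ell\le L$ and all $\ell$-sets $U$ at $e$. Put $Y_e:=|I_e|+J_e+K^{-1}$. By (9.1) and the choice of $L$,
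$$|I_e(G\setminus U)|\le\lambda^{\ell-1}Y_e\quad\text{for all $\ell$-sets $U$ at $e$ with }\ell\le L+1.\tag{9.2}$$
We follow
$$\mathcal E(t):=\mathbb E\sum_{e\in G_t}\big(I_e^2+\varepsilon^{-2}J_e^2\big).$$
All drifts below are divided by $K(t)^{r-1}$. An error is *negligible* if its expectation is $O(K^{-1}\tau N)$.

*Atypical edges.* Suppose first that $K(t)\le\theta K$. Let $A$ be the kernel $A_{G_t}$ at scale $K(t)$, and let $\kappa:=2K^{-\varepsilon/2}$. Call $e\in G_t$ *typical* if $|K(t)^{1-r}d_{G_t}(e)-1|\le\varepsilon$, and $A(h,f)\le\kappa$ for all $f$ and all $h$ within distance $L$ of $e$ in $B^*$.

By Lemmas 5.3 and 7.5, the graph $G_t$ differs in $O(K^{-\varepsilon M}\tau N)$ edges in expectation from a graph $H\subseteq B$ in a $K(t)$-frame. Hence the number of atypical edges, the sum of the absolute entries of $A-A_H$, and the variable $Z$ from Lemma 7.2 all have expectation at most $K^{O(L)-\varepsilon M}\tau N$. All other quantities below are at most $K^{O(1)}$. We choose $M$ so large that ignoring atypical edges and replacing $A$ by $A_H$ cause negligible errors.

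The roots of $\chi$ are at least $-\varepsilon/2$, so $x\ge-\varepsilon-O_\varepsilon(\chi(x)^2)$ on $[-2r,2r]$. Lemma 7.2 with $j=2$ now gives, up to a negligible error,
$$\langle I,AI\rangle\ge-2\varepsilon\sum_eI_e^2.\tag{9.3}$$

*The drift of $I$.* Write $G$ for the current graph and fix $e\in G$. In what follows, $F'$ ranges over copies in $G$. For a function $\psi$ of the time and the graph, let
$$\mathcal D\psi:=\partial_t\psi+w\sum_{F'\not\ni e}\big(\psi(G\setminus F')-\psi(G)\big).$$
Before normalization, the drift of $\psi^2\mathbf 1[e\in G]$ is at least $2\psi\,\mathcal D\psi-d_G(e)\psi^2$. The backward equation for $\Phi$, applied at $G$ and at $G\setminus e$, gives
$$\mathcal DI_e=d_G(e)I_e+w\sum_{F'\ni e}Q_{F'}(G),\qquad Q_{F'}(G):=\Phi_t(G\setminus e)-\Phi_t(G\setminus F').\tag{9.4}$$
Copies through $e$ that are not scattered contribute $o(\tau N)$ in expectation after summing over $e$, and we ignore them.

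Deleting the edges of $F'\setminus e$ one at a time writes $Q_{F'}(G)$ as a sum of terms $I_f(G\setminus U_f)$ with $U_f\subseteq F'\setminus f$. By Lemma 8.3, we may restrict $U_f$ to the block of $f$ at a cost of $o(1)$. Each term is then within $J_f$ of $I_f$. Using (9.3), the drift of $\sum I_e^2$ is, up to a negligible error, at least
$$(1-\varepsilon)\sum I_e^2+2\langle I,AI\rangle-2\langle|I|,AJ\rangle\ \ge\ (1-(5+2r)\varepsilon)\sum I_e^2-\frac{2r}\varepsilon\sum J_e^2.\tag{9.5}$$

*The drift of $J$.* Let $e$ be typical, and let $\ell$ and $U$ attain the maximum in $J_e$. Put $G^-:=G\setminus U$ and $\Delta:=I_e(G)-I_e(G^-)$. The drift of $J_e^2$ is at least that of $\lambda^{2-2\ell}\Delta^2$ with $U$ held fixed. Applying (9.4) at $G$ and at $G^-$ gives
$$\begin{aligned}
\mathcal D\Delta-d_G(e)\Delta={}&w\sum_{F'\ni e,\ F'\cap U\ne\emptyset}\big(I_e(G^-)+Q_{F'}(G)\big)+w\sum_{F'\ni e,\ F'\cap U=\emptyset}\big(Q_{F'}(G)-Q_{F'}(G^-)\big)\\
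&-w\sum_{F'\not\ni e,\ F'\cap U\ne\emptyset}\big(I_e(G^-\setminus F')-I_e(G^-)\big).
\end{aligned}$$

A term of the second sum is a second difference at $G\setminus e$ with respect to $F'\setminus e$ and $U$. A term of the third sum is, up to sign, a second difference at $G^-$ with respect to $e$ and $F'\cap G^-$. Apply Lemma 8.2 at $e$ for the first two sums, and at each $h\in U\cap G$ for the third. Together with Lemma 8.3, it shows that all terms are $o(1)$ except for copies of total normalized rate $O(L\kappa)$.

For these remaining copies, we telescope as before and use Lemma 8.3 to discard deleted edges that are far away. This leaves only $(\ell+1)$-sets. By (9.2), a term of the first two sums is $O(\lambda^\ell\sum_{f\in F'}Y_f)$. A term of the third sum is $O(\lambda^\ell Y_e)$, apart from copies of total rate $o(1)$. The Cauchy–Schwarz inequality yields
$$\frac{\lambda^{1-\ell}|\mathcal D\Delta-d_G(e)\Delta|}{K(t)^{r-1}}\le O_\varepsilon(\lambda\kappa^{1/2})\big(Y_e+(AY^2)_e^{1/2}\big)+o(1).$$
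Since $\lambda\kappa^{1/2}=O(K^{-\varepsilon/8})$, the drift of $\sum J_e^2$ is, up to a negligible error, at least
$$(1-\varepsilon)\sum J_e^2-\varepsilon^3\sum(I_e^2+J_e^2).\tag{9.6}$$

*Integration.* By (9.5) and (9.6), for almost all $t$ with $K^\varepsilon\le K(t)\le\theta K$,
$$K(t)^{1-r}\mathcal E'(t)\ge(1-10r\varepsilon)\mathcal E(t)-O(K^{-1}\tau N).$$
For $\theta K\le K(t)\le K$, condition (F1) bounds all normalized degrees by $O(1)$ and all entries of $A$ by $\kappa$. The same calculation then holds with $-O(1)$ in place of $1-10r\varepsilon$, which costs only a constant factor. When $K(t)=K^\varepsilon$, (9.1) gives $\mathcal E(t)\le K^{3r\varepsilon}\tau N$. As $K(t)^{r-1}dt=-d\log K(t)$, we conclude that
$$\mathcal E(t(K))=O(K^{-1+14r\varepsilon}\tau N).$$
This proves the lemma if $\varepsilon$ is small. ∎

*Proof of Lemma 9.1.* Write $\Phi:=\Phi_{t(K)}$. Let $G^u$ consist of $B^-$ and a $u$-random subset of $G\setminus B^-$. Each $G^u$ lies in the frame. Differentiating in $u$ and using Lemma 9.2, the Cauchy–Schwarz inequality and (7.1), we obtain
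$$\begin{aligned}
\mathbb E|\Phi(G\cap B^*)-\Phi(B^-\cap B^*)|&\le\int_0^1\frac1u\,\mathbb E\sum_{e\in(G^u\cap B^*)\setminus B^-}|I_e(G^u\cap B^*)|\,du\\
&\le2\big(\mathbb E|B\setminus B^-|\cdot K^{-1}\eta^{-1}\tau N\big)^{1/2}=O(\eta^{1/2}\tau N).
\end{aligned}$$
The same holds with $W\cap B$ in place of $G$. By Lemmas 5.2(2) and 5.3, restoring the edges of $B\setminus B^*$ and $W\setminus B$ causes a smaller error. ∎

## 10. The sparse setting

Let $(W_t)$ be the process started from a $K\tau$-random graph $W$. For $\emptyset\ne S\subseteq F$, let $\mu_t(S)$ be the probability that a fixed copy of $S$ lies in $W_t$, divided by $\tau^{|S|}$. For a single edge, we write $x_n^K(t)$ instead. Thus $\mathbb E|W_t|=x_n^K(t)\tau N$ and
$$\frac d{dt}x_n^K(t)=-\mu_t(F).\tag{10.1}$$

**Lemma 10.1.** *Fix $t\ge t(K)$.*

1. *The sequence $x_n^K(t)$ converges to a limit $x^K(t)$.*
2. *If $S$ is the union of distinct blocks $C_1,\dots,C_s$, then $\mu_t(S)=\prod_i\mu_t(C_i)+o(1)$.*

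*Proof.* We express survival in terms of bounded configurations. For (1), we explore these through minimal extensions, as in Shelah and Spencer [13].

Associate a *mark* with each copy of $F$, and call it present if the clock rings between $t(K)$ and $t$. This happens with probability $(c+o(1))n^{-\operatorname{exc}(F)}$ for some constant $c$, and this probability is bounded away from one. An *element* is an edge or a mark. For a nonempty set $X$ with $a$ edges and $b$ marks that covers $v(X)$ vertices, let
$$\operatorname{exc}(X):=v(X)-k-(a-1)/\rho-b\operatorname{exc}(F).$$
Call $X$ a *cluster* if it has excess zero and no nonempty subset of negative excess. A copy of $F$ together with its mark is a cluster.

Given a present configuration, the expected number of present sets of a given type that meet it is of order $n^{\operatorname{exc}(X)-\operatorname{exc}(X_0)}$. Here $X_0$ is the trace of $X$ on the configuration, and isolated vertices of the trace count towards its excess. So, given $e\in W$, with high probability no bounded present set containing $e$ has negative excess. By submodularity, the union of two intersecting bounded present clusters is then a cluster whenever one of them contains $e$.

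*Truncation.* Disable every marked copy in $W$ that meets more than $\Lambda$ others. By Lemma 5.2, this affects $O_K(\tau N/\Lambda)$ copies in expectation. By the theorem of [6], it changes the outcome by $O_K(\tau N/\Lambda)$ edges in expectation. Among the remaining copies, the probability that an edge starts a path of $\ell$ copies with decreasing times is at most $(\Lambda+1)^\ell/\ell!$.

Therefore, for every $\delta>0$, there are $L$ and a graph $\hat W\subseteq W$ with $\mathbb E|W_t\triangle\hat W|\le\delta\tau N$ for large $n$, with the following property. Whether $e\in\hat W$ is determined, by a rule independent of $n$, by the present clusters with at most $L$ elements that contain $e$ and by the order in which their marks first ring. By Lemma 5.2(2), it suffices to prove both assertions for $\hat W$.

*Convergence.* Condition on $e\in W$. An *extension* of a cluster $X$ is a minimal cluster that properly contains $X$ and has at most $L$ further elements. Let $X_0:=\{e\}$, and let $X_{i+1}$ be the union of $X_i$ and all its present extensions. By the first moment bound, the size of $X_L$ is bounded in probability. With high probability, all $X_i$ with $i\le L$ are clusters, and $X_L$ contains every present cluster with at most $L$ elements that contains $e$. So it suffices to show that the isomorphism type of $(X_0,\dots,X_L)$ converges in distribution.

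Fix a possible type. The number of its placements times the probability that a placement is present converges, since the excess is zero. A present placement is the true sequence exactly if no extension of any $X_i$ with $i<L$ is present, other than those inside $X_L$.

By minimality, every set strictly between a cluster and one of its extensions has positive excess. Hence the forbidden extensions of $X_i$ that use further vertices or elements of $X_L$ have total probability $o(1)$. For the others, consider the distinct sets $Y$ of new elements. The product $\prod_Y(1-\mathbb P[Y\text{ is present}])$ converges. Again by minimality, the expected number of intersecting present pairs is $o(1)$. Janson's inequality [1, Theorem 8.1.1] states that the probability that no $Y$ is present lies between this product and the product times $\exp(O(\Delta))$, where $\Delta$ is that expected number, provided that the individual probabilities are bounded away from one. This proves (1).

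*Factorization.* Fix a copy of $S$ and condition on $S\subseteq W$. The event $C_i\subseteq\hat W$ is determined by the bounded clusters containing an edge of $C_i$. If such a cluster uses a vertex of $S$ outside $C_i$, then its trace on $S$ has positive excess. With high probability there is no such cluster, so we ignore these. Let $f_i$ be the resulting indicator. It does not depend on the edges of $S\setminus C_i$.

Since $\operatorname{exc}(C_i\cup C_j)>0$, distinct blocks share fewer than $k-1/\rho$ vertices. If clusters for $C_i$ and $C_j$ have a nonempty set $Y$ of common elements, then the exponent of $n$ in the expected number of such pairs is at most
$$|V(C_i)\cap V(C_j)|-(k-1/\rho)-\operatorname{exc}(Y)<0.$$
Now resample the elements, with their ring times, one at a time in the usual telescoping formula for a covariance. An element contributes to $\operatorname{Cov}(f_1,f_2\cdots f_s)$ only if it completes a cluster for each of the two functions. So this covariance is at most a constant times the expected number of intersecting pairs, which is $o(1)$. Induction on $s$ proves (2). ∎

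## 11. Proofs for the main theorems

*Proof of Theorem 1.3.* We may assume that $n$ is large. Let $K:=p/\tau$. If $K_0\le K\le\theta/\tau$, then Lemma 7.5, (F3) and (7.1) give a $p$-random graph $W$ with $\mathbb E|G_{t(K)}\triangle W|=O(\eta^2pN)$. For $p>\theta$, the same follows from Lemma 6.1 applied to the complete graph, for which the solution is $x_e=p$.

The graphs $H(i)$ and $G_{t(K)}$ are nested and differ in at most $\big||G_{t(K)}|-pN\big|+r$ edges. This proves the theorem for $K\ge K_0$. The range $1\le K<K_0$ follows by monotonicity after increasing $C$. ∎

*Proof of Theorem 1.2.* Let $(G_t)$ be the process in the theorem. We first treat a fixed time, then the end of the process, and finally we show that the limit is positive.

*A fixed time.* Fix $T\ge1$ and a large $K$, and take $H$ and its frame from Lemma 7.5. By Lemmas 7.5 and 9.1, every observable satisfies
$$|\mathbb E\phi(G_T)-\mathbb E\phi(W_T)|=O(\eta^{1/2}\tau N)\tag{11.1}$$
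for large $n$. Let $\phi$ be the number of edges. The Efron–Stein inequality and (9.1) give $\operatorname{Var}\Phi_{t(K)}(W)=O_K(\tau N)$. Applied to the clocks, with the bound on $\mathbb E|X_f|^2$ from Lemma 8.3, it gives $\operatorname{Var}(|H_T|\mid H)=O_K(|H|)$. Since $F$ is non-degenerate, it is not a matching, and so $\tau N\to\infty$. Lemmas 9.1 and 10.1 therefore yield
$$\limsup_{n\to\infty}\ \mathbb E\Big|\frac{|G_T|}{\tau N}-x^K(T)\Big|=O(\eta^{1/2}).$$
It follows that $x^K(T)$ tends to a limit $x(T)$ as $K\to\infty$, and that $|G_T|/(\tau N)\to x(T)$ in $L^1$. The function $x$ is non-increasing. Let $x(\infty)$ be its limit.

*Termination.* By (10.1), we have $(T-1)\mu_T(F)\le x_n^K(1)$, which is $O(1)$ by Lemma 7.5. By Lemma 10.1(2), for large $T$ and $n$ some block $C$ has $\mu_T(C)=O(T^{-1/r})$. Then $\mathbb E\phi_C(W_T)=O(T^{-1/r}\tau N)$. Choosing $K$ large in (11.1) gives the same bound for $\mathbb E\phi_C(G_T)$.

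After time $T$, the process makes at most $\nu_C(G_T)\le(r+1)\phi_C(G_T)$ steps. Letting $T\to\infty$ proves convergence in $L^1$, with $c_F:=x(\infty)/k!$.

*Positivity.* Suppose that $x(\infty)=0$. Consider the process $(W_t)$ started at a large fixed scale $K_1$, and fix $e\in V$. If $e$ is present initially, then until its deletion the other edges evolve as if $e$ were absent. As $e\notin W$ with probability $1-o(1)$, we obtain
$$x_n^{K_1}(T)=K_1\,\mathbb E\exp\Big(-\int_{t(K_1)}^Td_{W_t}(e)\,dt\Big)+o(1).\tag{11.2}$$
In particular, $x^{K_1}(T)>0$ by Jensen's inequality.

For $K_0\le K\le\theta K_1$ and $t\ge1$, Lemmas 7.5(2) and 5.2(2) give
$$\mu_t(S)=O\big(K^{-1}+K^r\,x_n^{K_1}(t)^{1/2}\big).$$
Let $\mathcal G$ be the event that $e$ lies in no copy in $W_{T_1}\cup\{e\}$ of a block with at least two edges. Its complement has probability $O(\sum\mu_{T_1}(C\setminus h))$, where the sum is over such blocks $C$ and over $h\in C$. Since $x(\infty)=0$, we may choose $K$ and then $T_1\ge1$ such that $\mathbb P[\mathcal G]\ge1-1/r$ and $x_n^{K_1}(T_1)\le1$ for all large $K_1$ and $n$.

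We first bound the integral in (11.2) up to time $T_1$. For $K_0\le K\le\theta K_1$, compare $W_{t(K)}$ with the binomial graph of the frame from Lemma 7.5 and average over $e$. Lemma 7.5(2), Lemma 5.2(2) with (7.1), and Lemma 5.1 give
$$\mathbb E\max\{K^{1-r}d_{W_{t(K)}}(e)-1,\,0\}=O(\eta).$$
This is integrable with respect to $d\log K$. By monotonicity of $d_{W_t}(e)$, the remaining times before $T_1$ contribute $O(T_1)$ in expectation. So the integral up to $T_1$ is at most $\log K_1+Z$, where $Z\ge0$ and $\mathbb EZ=O(T_1)$.

On $\mathcal G$, only copies in which $\{e\}$ is a block contribute after time $T_1$. Let $Z'$ be the integral of their contribution from $T_1$ to $T$, and let $b\le r-2$ be the number of single-edge blocks of $F$. By Lemma 10.1(2) and (10.1),
$$\mathbb EZ'=\frac br\log\frac{x_n^{K_1}(T_1)}{x_n^{K_1}(T)}+o(1)\le\frac{r-2}r\log\frac1{x^{K_1}(T)}+o(1).$$
Applying Jensen's inequality conditionally on $\mathcal G$ in (11.2) gives
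$$x^{K_1}(T)\ge c\cdot x^{K_1}(T)^{(r-2)/(r-1)},$$
where $c>0$ depends only on $F$ and $T_1$. Hence $x^{K_1}(T)\ge c^{r-1}$ for all $T\ge T_1$ and all large $K_1$. This contradicts $x(\infty)=0$. ∎

Theorem 1.1 is the case $k=2$ and $p=1$ of Theorem 1.2.

## 12. Concluding remarks

The proof identifies the constant as
$$c_F=\frac1{k!}\lim_{T\to\infty}\lim_{K\to\infty}x^K(T).$$
For strictly $k$-balanced $F$, its value is known from [9, 10]. We do not know whether it has a closed form when the densest subgraphs of $F$ overlap, even for the diamond.

For degenerate $F$, Lemma 8.2 can fail. For example, if $F$ is a star, then a constant proportion of the copies through an edge contain another edge at a given endpoint. We expect that Theorem 1.2 nevertheless holds for every $F$ that is not a matching.
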